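\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[inner=3cm,outer=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\dd}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\x}{\times}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\plo}{\phi^{\mathrm{lo}}}
\newcommand{\phh}{\phi^{\mathrm{hi}}}
\newcommand{\tP}{\tilde P}
\newcommand{\pv}{\operatorname{p.v.}}

\title{Global Wellposedness of the 3D Half-Wave Maps Equation in the Critical Sobolev Space}
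\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Small data global regularity for half-wave maps in the critical Sobolev space is known in dimensions $n\geq4$. In three dimensions, where the $L^2_tL^\infty_x$ Strichartz estimate fails, it has been proved only for Besov data with angular regularity and weighted decay. We remove these assumptions. We prove global wellposedness, unconditional uniqueness and scattering for data in $H^{3/2}(\R^3)$ which is small in $\dot H^{3/2}$, by an argument valid for all $n\geq3$. The missing endpoint is replaced by a norm measuring pointwise multipliers from $V^2$ to $L^2_{t,x}$. We also show that neither the regularity nor the dimension can be lowered: there is norm inflation in $H^s(\R^3)$ for $1\leq s<3/2$, and in $H^s(\R^2)$ for $1\leq s<5/4$, a range containing the critical exponent.
\end{abstract}

\maketitle
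\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
We study the Cauchy problem for half-wave maps $\phi:\R\x\R^n\to\Sp^2$,
\begin{equation}\label{HWM}
\begin{cases}
\dd_t\phi=\phi\x\La\phi,\\
\phi(0,\cdot)=f,
\end{cases}
\qquad\La:=(-\Delta)^{1/2}.
\end{equation}
The rescaling $\phi\mapsto\phi(\lambda t,\lambda x)$ preserves the equation, and singles out $\dot H^{n/2}$ and the smaller space $\dot B^{n/2}_{2,1}$ as critical. The conserved energy controls only $\dot H^{1/2}$, so in dimensions $n\geq2$ a global theory for small data has to rest on dispersion.

Krieger and Sire \cite{KS} differentiated \eqref{HWM} in time to obtain a nonlocal variant of the wave maps equation, and proved global regularity for small data in $\dot B^{n/2}_{2,1}$ when $n\geq5$. Kiesenhofer and Krieger \cite{KK} reached $n=4$. Smallness in $\dot H^{n/2}$ was shown to suffice by Liu \cite{Liu} for $n\geq5$, and by Reyes Farina and Schikorra \cite{RS} for $n\geq4$. A conditional uniqueness theorem for $n\geq3$ is proved in \cite{ERS}. The existence proofs use Strichartz estimates which are $L^2$ in time, and these are false when $n=3$ (see \cite{Tao3}). To our knowledge the best result in three dimensions is that of Marsden \cite{Ma}. She obtains a global smooth solution for smooth data, constant outside a compact set, under the condition
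$$
\|\langle\Omega\rangle f\|_{\dot B^{3/2}_{2,1}}+\|\langle\Omega\rangle(x\cdot\na)f\|_{\dot B^{3/2}_{2,1}}\ll1,
$$
where $\langle\Omega\rangle$ stands for up to one angular derivative.

Our main theorem dispenses with the angular derivatives, the weights and the $\ell^1$ summation over frequencies. Fix $p\in\Sp^2$, and let $H^s_p$ be the set of maps $f:\R^n\to\Sp^2$ with $f-p\in H^s$. A solution is called \emph{smooth} if it is a smooth function of time with values in $H^\infty_p$.

\begin{theorem}\label{main}
Let $n\geq3$. There is $\eps=\eps(n)>0$ such that the following holds for all $f\in H^{n/2}_p$ with
$$
\|f\|_{\dot H^{n/2}}<\eps.
$$
\begin{enumerate}
\item The problem \eqref{HWM} has a solution $\phi\in C(\R;H^{n/2}_p)$. It is unique in $C(J;H^{n/2}_p)$ for every interval $J\ni0$, and it is smooth if $f\in H^\infty_p$.
\item For $1\leq s\leq n$ and $1\leq q\leq\infty$,
\begin{equation}\label{bounds}
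\sup_{t\in\R}\|\phi(t)\|_{\dot B^s_{2,q}}\lesssim\|f\|_{\dot B^s_{2,q}}.
\end{equation}
\item The map $f\mapsto\phi$ is continuous from $H^{n/2}_p$ to $L^\infty(\R;H^{n/2}_p)$, and any two such solutions satisfy
\begin{equation}\label{lip}
\sup_{t\in\R}\|\phi(t)-\phi'(t)\|_{L^2}\lesssim\|f-f'\|_{L^2}.
\end{equation}
\item There are $f_\pm\in H^{n/2}(\R^n;p^\perp)$ such that $\|\phi(t)-p-e^{tp\x\La}f_\pm\|_{H^{n/2}}\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

Here $e^{tp\x\La}$ is the propagator of $\dd_tv=p\x\La v$. The assumption $f-p\in L^2$ is qualitative: no constant depends on $\|f-p\|_{L^2}$. The case of interest is $n=3$. We allow $n\geq4$, where global existence is known, because it costs nothing.

For wave maps the critical small data theory extends to $n=2$ \cite{Tao1,Tat}. Our second theorem shows that for half-wave maps it does not, and that the exponent $3/2$ is optimal for $n=3$.

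\begin{theorem}\label{illposed}
Let $\delta>0$.
\begin{enumerate}
\item Let $n\in\{2,3\}$ and $1\leq s<\frac{n+3}4$. There is a smooth solution of \eqref{HWM} on an interval $[0,T]$ with
$$
T<\delta,\qquad\|\phi(0)-p\|_{H^s}<\delta,\qquad\|\phi(T)\|_{\dot H^s}>\delta^{-1}.
$$
\item Let $n=2$ and $m\in\mathbb N$. There is a smooth solution on some interval $[0,T]$ with $\|\phi(0)-p\|_{H^m}<\delta$ and $\|\phi(T)\|_{\dot H^1}>\delta^{-1}$.
\end{enumerate}
\end{theorem}

By (2), the bound \eqref{bounds} fails in two dimensions in both $\dot H^1$ and $\dot B^1_{2,1}$. We do not decide whether small smooth data in two dimensions can actually lead to blow-up.

Let us explain how the endpoint is avoided. The terms which call for it are cubic, with two low frequency factors acting as a potential on a high frequency wave. Their resonant part has no null structure. However, the norm $L^2_tL^\infty_x$ is only used to multiply a function in $L^\infty_tL^2_x$ into $L^2_{t,x}$, and the function being multiplied is close to a free wave. We therefore use the weaker norm
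$$
\|g\|_B:=\sup\{\|gw\|_{L^2_{t,x}}:\|w\|_{V^2}\leq1\},
$$
where $V^2$ is the space of waves of bounded quadratic variation. In Lemma \ref{key} we show that in three dimensions the endpoint estimate holds without loss once $L^2_tL^\infty_x$ is replaced by $B$. Bilinear estimates in atomic spaces beyond $U^2$ were proved for transversal waves by Candy \cite{Ca}, and applied to wave maps by Candy and Herr \cite{CH}. Our estimate needs no transversality. It follows from the free wave estimate of Klainerman and Machedon \cite{KM} by a short almost orthogonality argument in time.

The norm $B$ depends only on $|g|$ and is translation invariant. It is thus well suited to pointwise estimates, and we can work with the first order equation \eqref{HWM} and the singular integral form of $\La$. We write the linearised equation in a frame obtained by parallel transport along a regularisation of $\phi$. This is a continuous form of Tao's microlocal gauge \cite{Tao1}, in the spirit of \cite{Tao2,Tat}. In this frame all coefficients are products of two functions controlled in $B$. The tangential parts of the Littlewood-Paley pieces of $\phi$ solve the linearised equation up to errors which need only non-endpoint Strichartz estimates.

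\bigskip

The paper is organised as follows. Section \ref{prelim} contains the function spaces and the bilinear estimate. In Section \ref{reduction} we reduce Theorem \ref{main} to a priori estimates, which are proved in Sections \ref{gauge}--\ref{together}. Theorem \ref{illposed} is proved in Section \ref{inflation}. Both arguments start from the following classical local result, whose proof we recall in Section \ref{local}.

\begin{theorem}\label{LWP}
Let $n\geq2$ and $f\in H^\infty_p$. Then \eqref{HWM} has a unique maximal smooth solution, and $\|\phi(t)-p\|_{L^2}$ is conserved. The solution extends past any finite time up to which $\|\na\phi\|_{L^\infty}+\|\La\phi\|_{L^\infty}$ remains bounded. If the data depends smoothly on a parameter, so does the solution.
\end{theorem}

\bigskip

We end with a word on dimension one, where \eqref{HWM} originated as a continuum limit of Haldane-Shastry and Calogero-Moser spin systems \cite{ZS,LS} and is completely integrable. G\'erard and Lenzmann proved global wellposedness for rational data on the line \cite{GL1} and in $H^{1/2}$ on the torus \cite{GL2}; see \cite{TT} for the energy space on the line. Integrability plays no role in Theorem \ref{main}, but it lies behind Theorem \ref{illposed}. There we transplant to $\R^n$ an explicit two-soliton solution of a resonant equation related to the cubic Szeg\H{o} equation \cite{GG}. The use of such two-solitons to produce norm growth for half-wave equations goes back to Pocovnicu \cite{Po}; see also \cite{GLPR}.

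\subsection{Notation}
Implicit constants depend only on $n$ unless stated otherwise. We put $\delta_hg(x)=g(x+h)-g(x)$, so that
$$
\La g=-\pv\int K(h)\,\delta_hg\,dh,\qquad K(h)=c_n|h|^{-n-1},\qquad c_1=1/\pi.
$$
Fix a smooth radial function $\chi$ supported in $\{|\xi|\leq2\}$ and equal to $1$ on $\{|\xi|\leq1\}$. The multiplier with symbol $\chi_k(\xi)=\chi(2^{-k}\xi)-\chi(2^{1-k}\xi)$ is denoted $P_k$. We write $\phi_k=P_k\phi$ and $\tP=\sum_{|j|\leq3}P_j$. In particular $\phi_0$ is a Littlewood-Paley piece and not the data. The dot product is extended bilinearly to $\mathbb C^3$. We abbreviate $L^q_tL^r_x$ to $L^qL^r$. If $Z,Z'$ are two such spaces, $Z\cdot Z'$ is the mixed Lebesgue space in which H\"older's inequality places the product.

\section{Preliminaries}\label{prelim}
Until the end of Section \ref{together} we assume $n\geq3$. Functions defined for $t\in[0,T)$ are extended by zero, and all constants are independent of $T$.

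\subsection{Function Spaces and Linear Estimates}
A $U^q$ atom is a function $\sum_j1_{I_j}(t)e^{it\La}g_j$, where the $I_j=[a_j,b_j)$ are finitely many disjoint intervals and $\sum_j\|g_j\|_{L^2}^q\leq1$. The associated atomic space is $U^q$. For a right-continuous $w:\R\to L^2$ vanishing outside a bounded interval, let
$$
\|w\|_{V^2}^2=\sup_{t_0<\dots<t_N}\sum_j\|e^{-it_j\La}w(t_j)-e^{-it_{j-1}\La}w(t_{j-1})\|_{L^2}^2.
$$
We use the following standard facts \cite{HHK,KTV}. First,
\begin{equation}\label{emb}
\|w\|_{L^\infty L^2}+\|w\|_{U^3}\lesssim\|w\|_{V^2}\lesssim\|w\|_{U^2}.
\end{equation}
Second, if $\psi\in C^1([0,T];H^1)$ then its restriction to $[0,T)$ lies in $U^2$, and
\begin{equation}\label{duality}
\|\psi\|_{U^2}\lesssim\|\psi(0)\|_{L^2}+\sup_{\|w\|_{V^2}\leq1}\Big|\int_0^T\langle(\dd_t-i\La)\psi,w\rangle\,dt\Big|.
\end{equation}
Bounded Fourier multipliers in $x$, and in particular translations, act boundedly on $V^2$.

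The norm $B$ from the introduction is monotone in $|g|$, is invariant under spatial translations, and obeys Minkowski's inequality. Moreover
\begin{equation}\label{B}
\|g\|_B\lesssim\|g\|_{L^2L^\infty},\qquad\iint|g_1g_2w_1w_2|\,dx\,dt\leq\|g_1\|_B\|g_2\|_B\|w_1\|_{V^2}\|w_2\|_{V^2}.
\end{equation}
We also need the Strichartz spaces
$$
E^\theta=L^{1/\theta}L^{2/(1-2\theta)}\quad\Big(0\leq\theta\leq\theta_0:=\frac{n-1}{2n}\Big),\qquad X=E^{\theta_0},\qquad Y=E^{1/n}.
$$
For $n=3$ we have $X=Y=L^3L^6$. In general
\begin{equation}\label{holder}
X\cdot X\cdot Y=L^1L^2,\qquad X\cdot E^{1/2n}=L^2L^2.
\end{equation}
Define
$$
\|g\|_{S_k}=\|g\|_{L^\infty L^2}+2^{-(n-1)\theta_0k}\|g\|_X+2^{-(n-1)k/2}\|g\|_B,\qquad\|\phi\|_S^2=\sum_k2^{nk}\|\phi_k\|_{S_k}^2.
$$
By H\"older's inequality, $\|g\|_{E^\theta}\leq2^{(n-1)\theta k}\|g\|_{S_k}$. The norm $S$ is invariant under dyadic rescaling.

\subsection{A Substitute for the Endpoint Strichartz Estimate}
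\begin{lemma}\label{key}
For all $k\in\mathbb Z$ we have $\|P_k\psi\|_{S_k}\lesssim\|\psi\|_{U^2}$.
\end{lemma}
\begin{proof}
By scaling let $k=0$. Each of the three norms is square-subadditive over disjoint time intervals, so it is enough to treat a free wave $v=e^{it\La}P_0g$ with $\|g\|_{L^2}=1$. The $X$ bound is a Strichartz estimate \cite{KT}. For $n\geq4$, so is the bound in $L^2L^\infty$, which implies the one in $B$. Let $n=3$. By \eqref{emb} it remains to prove $\|vw\|_{L^2L^2}\lesssim1$ for every $U^3$ atom $w$.

\emph{Step 1: one free wave.} We recall from \cite{KM} that
\begin{equation}\label{free}
\|v\,e^{it\La}g'\|_{L^2L^2}\lesssim\|g'\|_{L^2}.
\end{equation}
Indeed, by Plancherel and Cauchy-Schwarz it suffices to bound
$$
\int_{|\eta|\leq2}\delta(\tau-|\eta|-|\xi-\eta|)\,d\eta
$$
uniformly in $(\tau,\xi)$. In the coordinates $\rho=|\eta|$, $\rho'=|\xi-\eta|$ the volume element is $2\pi|\xi|^{-1}\rho\rho'\,d\rho\,d\rho'$, and $|\rho-\rho'|\leq|\xi|$. So $\rho$ ranges over a set of length at most $\min(2,|\xi|)$, and the integral is $\lesssim|\xi|^{-1}(2+|\xi|)\min(2,|\xi|)\lesssim1$.

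\emph{Step 2: many intervals.} Let $I_1,\dots,I_N$ be disjoint bounded intervals, let $w_j$ be free waves of unit $L^2$ norm, and put $a_j=\|vw_j\|_{L^2(I_j\x\R^3)}$. We claim that
\begin{equation}\label{N34}
\sum_{j=1}^Na_j\lesssim N^{3/4}.
\end{equation}
Choose $G_j$ of unit norm in $L^2(I_j\x\R^3)$ with $a_j=\iint vw_j\overline{G_j}$. Then $a_j=\langle g,h_j\rangle$, where
$$
h_j=\int_{I_j}e^{-it\La}P_0(\overline{w_j}G_j)\,dt.
$$
The dual form of \eqref{free} gives $\|h_j\|_{L^2}\lesssim1$. Since $\|\overline{w_j}G_j\|_{L^2L^1}\leq1$, the dispersive estimate $\|e^{it\La}P_0^2\|_{L^1\to L^\infty}\lesssim|t|^{-1}$ and Cauchy-Schwarz also give
$$
|\langle h_j,h_l\rangle|^2\lesssim\int_{I_j}\int_{I_l}\frac{ds\,dt}{|t-s|^2}.
$$
Fix $j$ and consider the intervals $I_l$ which are at least as long as $I_j$. Apart from $I_j$ itself and the nearest one on each side, they all lie at distance at least $|I_j|$ from $I_j$. Hence
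$$
\sum_{l:\,|I_l|\geq|I_j|}|\langle h_j,h_l\rangle|^2\lesssim1+|I_j|\int_{|I_j|}^\infty\frac{dt}{t^2}\lesssim1.
$$
By symmetry $\sum_{j,l}|\langle h_j,h_l\rangle|^2\lesssim N$. Cauchy-Schwarz over the $N^2$ pairs gives $\|\sum_jh_j\|_{L^2}^2\lesssim N^{3/2}$, which implies \eqref{N34}.

\emph{Step 3: atoms.} Since \eqref{N34} applies to every subfamily, the $m$-th largest of the $a_j$ is $O(m^{-1/4})$. Thus $\sum a_j^6\lesssim1$. If $w=\sum_jb_j1_{I_j}w_j$ with $b_j\geq0$ and $\sum b_j^3\leq1$, then
$$
\|vw\|_{L^2L^2}^2=\sum a_j^2b_j^2\leq\Big(\sum a_j^6\Big)^{1/3}\Big(\sum b_j^3\Big)^{2/3}\lesssim1.\qedhere
$$
\end{proof}

\subsection{Regularising Maps into the Sphere}\label{regularise}
For $f\in H^{n/2}_p$ and $r\geq0$ let $f^r=\chi(rD)f=\varphi_r*f$. For $r>0$ the kernel $\varphi_r$ is even and has integral one. Since $|f|=1$,
$$
1-|f^r(x)|^2=\frac12\iint\varphi_r(y)\varphi_r(y+h)|\delta_hf(x+y)|^2\,dy\,dh.
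$$
Bernstein's inequality gives $\|\delta_hf\|_{L^{2n}}\lesssim|h|^{1/2}\|f\|_{\dot H^{n/2}}$. H\"older's inequality in $y$ then yields
\begin{equation}\label{nearsphere}
\big\||f^r|^2-1\big\|_{L^\infty}\lesssim\|f\|_{\dot H^{n/2}}^2.
\end{equation}
Let $\Pi\in C_c^\infty(\R^3;\R^3)$ equal $y/|y|$ for $\frac14\leq|y|\leq2$. For $g\in p+H^{n/2}$ with $|g|\leq2$ we have the Moser estimate $\|\Pi(g)\|_{\dot H^{n/2}}\lesssim\|g\|_{\dot H^{n/2}}$. Also $g\mapsto\Pi(g)$ is continuous on $p+H^{n/2}$ \cite{BM}. So if $\|f\|_{\dot H^{n/2}}$ is small, the maps $\Pi(f^r)$ lie in $H^\infty_p$ for $r>0$ and converge to $f$ in $H^{n/2}_p$ as $r\to0$.

\section{Reduction to main proposition}\label{reduction}
Set $\gamma=1-\frac1{2n}$ and $\omega(m)=\min(2^{\gamma m},2^{(n+1)m})$. The frequency envelope of the data is
$$
c_k[f]=\sum_j\omega(j-k)\|P_jf\|_{L^2}.
$$
By Young's inequality,
\begin{equation}\label{young}
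\big\|2^{sk}c_k[f]\big\|_{\ell^q}\lesssim\|f\|_{\dot B^s_{2,q}}\qquad(1\leq s\leq n,\ 1\leq q\leq\infty).
\end{equation}
The linearisation of \eqref{HWM} about a solution $\phi$ is
$$
\Lc v:=\dd_tv-\phi\x\La v-v\x\La\phi.
$$
A \emph{tangent field} is a real $v\in C^1([0,T];H^\infty)$ with $\phi\cdot v=0$. A \emph{frame} is a field $e=e_1+ie_2$ such that $(e_1,e_2,\phi)$ is a positive orthonormal basis at each point. For any frame and any vector $y\in\R^3$,
\begin{equation}\label{frameid}
e\cdot(\phi\x y)=i\,e\cdot y,\qquad y=\operatorname{Re}\big(\bar e\,(e\cdot y)\big)+(\phi\cdot y)\phi.
\end{equation}
In particular $|e\cdot v|=|v|$ for tangent fields. Fix a frame $e^\infty$ for the constant map $p$.

\begin{proposition}[Main Proposition]\label{mainprop}
There is $\eps_1>0$ with the following property. Let $\phi$ be a smooth solution on $[0,T]$ with data $f$, and suppose that on $[0,T)$
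\begin{equation}\label{boot}
\|\phi\|_S\leq\eps_1.
\end{equation}
\begin{enumerate}
\item There is a frame $e$, with $e(t)$ determined by $\phi(t)$ alone, such that
\begin{equation}\label{framelimit}
\|e(t)-e^\infty\|_{L^\infty}\lesssim\sum_k\|\phi_k(t)\|_{L^\infty},
\end{equation}
and such that every tangent field satisfies
\begin{equation}\label{linear}
\|e\cdot v\|_{U^2}\lesssim\|v(0)\|_{L^2}+\|\Lc v\|_{L^1L^2}.
\end{equation}
\item For all $k\in\mathbb Z$ we have $\|\phi_k\|_{S_k}\lesssim c_k[f]$.
\end{enumerate}
\end{proposition}

We record an identity which produces tangent fields. For any vector field $w$, equation \eqref{HWM} and the Jacobi identity
$$
(\phi\x w)\x\La\phi=(\phi\x\La\phi)\x w+\phi\x(w\x\La\phi)
$$
give
\begin{equation}\label{jacobi}
\Lc(\phi\x w)=\phi\x\big[\dd_tw-\La(\phi\x w)+\La\phi\x w\big].
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{mainprop}]
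By the symmetry $\phi(t)\mapsto-\phi(-t)$ it is enough to prove estimates forward in time.

\emph{Smooth data.} For a smooth solution, \eqref{B} and Bernstein's inequality give
\begin{equation}\label{crude}
\|\phi_k\|_{S_k}\lesssim(1+2^kT)^{1/2}\|\phi_k\|_{L^\infty L^2}.
\end{equation}
By \eqref{B} and dominated convergence, $\|\phi\|_S$ is a continuous function of $T$, whose limit as $T\to0$ is comparable to $\|f\|_{\dot H^{n/2}}$. As long as \eqref{boot} holds, part (2) and \eqref{young} give $\|\phi\|_S\lesssim\|f\|_{\dot H^{n/2}}$. So for small data \eqref{boot} persists on the whole interval of existence, and
\begin{equation}\label{envelope}
\sup_t\|\phi_k(t)\|_{L^2}\lesssim c_k[f].
\end{equation}
This bounds $\phi-p$ in $H^n$. Since $n>\frac n2+1$, the solution is global by Theorem \ref{LWP}.

\emph{The Lipschitz bound.} Here we follow the scheme of \cite{Tat,BIKT}. Let $\Dc$ be the set of $f\in H^{n/2}_p$ with $\|f\|_{\dot H^{n/2}}<\eps_0$, where $\eps_0$ is a sufficiently small constant. Take distinct $f,g\in\Dc\cap H^\infty_p$ and put $d=\|f-g\|_{L^2}$. Choose $r$ with $r^{n/2}=Cd$, where $C$ is so large that $\|f^r-g^r\|_{L^\infty}\leq\frac14$. Join $f$ to $g$ by the three paths
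$$
\Pi(f^\rho),\qquad\Pi\big((1-\theta)f^r+\theta g^r\big),\qquad\Pi(g^\rho)\qquad(0\leq\rho\leq r,\ 0\leq\theta\leq1).
$$
By Section \ref{regularise} these are smooth paths in $H^\infty_p$ along which the $\dot H^{n/2}$ norm is $O(\eps_0)$. Since $\|\dd_\rho f^\rho\|_{L^2}\lesssim\rho^{n/2-1}\|f\|_{\dot H^{n/2}}$, their total length in $L^2$ is $O(d)$. The derivative of the solution with respect to the path parameter is a tangent field with $\Lc v=0$. Integrating \eqref{linear} along the paths proves \eqref{lip} for smooth data.

\emph{Rough data.} Let $f\in\Dc$, and let $f^{(m)}\in\Dc\cap H^\infty_p$ converge to $f$ in $H^{n/2}_p$. The solutions are Cauchy in $L^\infty(\R;L^2)$ by \eqref{lip}. By \eqref{young} the sequences $(2^{nk/2}c_k[f^{(m)}])_k$ converge in $\ell^2$. Hence \eqref{envelope} makes the high frequency tails small, uniformly in $m$ and $t$, and the solutions converge in $L^\infty(\R;H^{n/2}_p)$.

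The limit $\Sc_tf$ solves \eqref{HWM} and inherits \eqref{lip} and \eqref{envelope}, and hence \eqref{bounds}. The same argument, applied to rough $f^{(m)}$, shows that it depends continuously on $f$. By approximation, $\Sc_t\Sc_hf=\Sc_{t+h}f$ whenever $f$ and $\Sc_hf$ lie in $\Dc$. We choose $\eps$ so that $\Sc_tf\in\Dc$ for all $t$ when $\|f\|_{\dot H^{n/2}}<\eps$.

\emph{Uniqueness.} We use an idea of Bressan \cite{Br} from the theory of conservation laws. Let $\phi\in C([t_0,t_1];H^{n/2}_p)$ be any solution with values in $\Dc$. Then $\phi\x\La\phi\in C_tL^2$, so $\phi-p\in C^1_tL^2$. The same is true of $h\mapsto\Sc_h\phi(t)$, and the two derivatives agree at $h=0$. By \eqref{lip},
$$
\|\Sc_{t_1-t-h}\phi(t+h)-\Sc_{t_1-t}\phi(t)\|_{L^2}\lesssim\|\phi(t+h)-\Sc_h\phi(t)\|_{L^2}=o(|h|).
$$
Thus $t\mapsto\Sc_{t_1-t}\phi(t)$ has derivative zero everywhere, and $\phi(t_1)=\Sc_{t_1-t_0}\phi(t_0)$. Since $\Dc$ is open, the set of times at which a solution with data $f$ equals $\Sc_tf$ is both open and closed.

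\emph{Scattering.} The convergence of the approximating solutions is uniform in time, so we may assume that $f$ is smooth. Then $\phi-p$ is bounded in $H^n$. Each $\phi_k$ belongs to $X([0,\infty)\x\R^n)$ and is uniformly Lipschitz in time with values in $L^{2n}$. Hence $\|\phi_k(t)\|_{L^\infty}\to0$ as $t\to\infty$, and by dominated convergence $\sum_k\|\phi_k(t)\|_{L^\infty}\to0$.

By \eqref{jacobi}, $\Lc(\phi\x p)=0$. So by \eqref{linear} and \eqref{frameid}, the function $e\cdot(\phi-p)=-e\cdot p$ is bounded in $V^2$ uniformly in $T$. It follows that $e^{-it\La}[e\cdot(\phi-p)]$ converges in $L^2$. By \eqref{framelimit} we may replace $e$ by $e^\infty$. Also $p\cdot(\phi-p)=-\frac12|\phi-p|^2$ tends to zero in $L^2$. In view of \eqref{frameid}, this proves (4) in $L^2$. Interpolation with the $H^n$ bound gives it in $H^{n/2}$.
\end{proof}

\section{The gauge transformation}\label{gauge}
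In this section and the next two, $\phi$ satisfies the hypotheses of Proposition \ref{mainprop}. Here we prove part (1). Put
$$
\alpha_k=2^{nk/2}\|\phi_k\|_{S_k},\qquad\beta(r)=\sum_k2^{-|k+\log_2r|/4n}\alpha_k.
$$
Then
\begin{equation}\label{beta}
\beta(r)\lesssim\eps_1,\qquad\beta(r)\leq\max\Big(\frac r\rho,\frac\rho r\Big)^{1/4n}\beta(\rho),\qquad\int_0^\infty\beta(r)^2\,\frac{dr}r\lesssim\eps_1^2.
\end{equation}
Let $(Z,\sigma)$ denote any one of the pairs
$$
(B,\tfrac12),\qquad(X,\gamma),\qquad(L^\infty L^{2n},\tfrac12).
$$
In each case $\|\phi_k\|_Z\lesssim2^{-\sigma k}\alpha_k$ and $\frac1{4n}<\sigma<1-\frac1{4n}$. Therefore
\begin{equation}\label{diff}
\|\delta_h\phi\|_Z\lesssim\sum_k\min(1,2^k|h|)2^{-\sigma k}\alpha_k\lesssim|h|^\sigma\beta(|h|).
\end{equation}

\subsection{Construction of the Frame}
By \eqref{nearsphere} we may define $\nu^r=\phi^r/|\phi^r|$ for $r\geq0$. It deforms $\nu^0=\phi$ to $\nu^\infty=p$.

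\begin{lemma}\label{nulemma}
Let $\dd$ be any of $\dd_r,\dd_{x_1},\dots,\dd_{x_n}$. Then $|\dd\nu^r|\lesssim r^{-1}$, and
$$
\|\dd\nu^r\|_Z+r\|\na\dd\nu^r\|_Z+\|\dd_t\nu^r\|_Z\lesssim r^{\sigma-1}\beta(r).
$$
\end{lemma}
\begin{proof}
By the chain rule it suffices to prove the same bounds for $\phi^r$. Both $r\dd\phi^r$ and $r^2\na\dd\phi^r$ have the form $\int r^{-n}\kappa(h/r)\delta_h\phi\,dh$ with $\kappa$ Schwartz. So for them we can use $|\phi|=1$ and \eqref{diff}. For the time derivative, the antisymmetry of $\phi(y)\x\phi(y')$ gives
$$
\dd_t\phi^r(x)=\frac12\iint\big(\varphi_r(x-y-h)-\varphi_r(x-y)\big)K(h)\,\phi(y)\x\delta_h\phi(y)\,dy\,dh.
$$
Its norm is therefore $\lesssim\int K(h)\min(1,|h|/r)|h|^\sigma\beta(|h|)\,dh\lesssim r^{\sigma-1}\beta(r)$.
\end{proof}

Define $e^r$ by parallel transport from $r=\infty$:
$$
\dd_re^r=-(e^r\cdot\dd_r\nu^r)\nu^r,\qquad\lim_{r\to\infty}e^r=e^\infty.
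$$
Since $\phi$ is smooth, $\dd_r\nu^r$ and its $(t,x)$ derivatives are $O(\langle r\rangle^{-1-n/2})$, with constants depending on $\phi$. Hence $e^r$ is a well-defined frame for $\nu^r$. It has bounded $(t,x)$ derivatives of all orders, and these tend to zero as $r\to\infty$. We take $e=e^0$. As $\dd_r\phi^r$ has frequency $\sim r^{-1}$, we have $\int_0^\infty\|\dd_r\phi^r\|_{L^\infty}dr\lesssim\sum_k\|\phi_k\|_{L^\infty}$, which proves \eqref{framelimit}.

In the variables $(r,t,x)$, the connection form $A=de^r_1\cdot e^r_2$ satisfies
\begin{equation}\label{de}
de^r=-iAe^r-(e^r\cdot d\nu^r)\nu^r.
\end{equation}
Its $dr$ component vanishes. For $\mu\in\{t,x_1,\dots,x_n\}$ we get $\dd_rA_\mu=\dd_\mu e^r_1\cdot\dd_re^r_2-\dd_re^r_1\cdot\dd_\mu e^r_2$, and so
\begin{equation}\label{A}
A^r_\mu=\int_r^\infty\Omega^\rho_\mu\,d\rho,\qquad\Omega^\rho_\mu=\nu^\rho\cdot(\dd_\rho\nu^\rho\x\dd_\mu\nu^\rho).
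\end{equation}
We write $A^r_x$ and $\Omega^\rho_x$ for the vectors of spatial components.

At a fixed time, let $\Gamma(x,h)$ be the polygonal path in $(r,x)$ space with vertices
$$
(0,x),\qquad(|h|,x),\qquad(|h|,x+h),\qquad(0,x+h).
$$
Set $\ell(x,h)=\int_{\Gamma(x,h)}(|d\nu|+|A|)$. The form $A$ contributes only on the middle segment, and there $|A_x^{|h|}|\lesssim\int_{|h|}^\infty\rho^{-1}|\dd_\rho\nu^\rho|\,d\rho$. Lemma \ref{nulemma} and \eqref{beta} therefore give
\begin{equation}\label{ell}
\|\ell(\cdot,h)\|_Z\lesssim\int_0^{|h|}\rho^{\sigma-1}\beta(\rho)\,d\rho+|h|^\sigma\beta(|h|)+|h|\int_{|h|}^\infty\rho^{\sigma-2}\beta(\rho)\,d\rho\lesssim|h|^\sigma\beta(|h|).
\end{equation}
By \eqref{de}, both $e^r$ and $\nu^r$ vary by $O(\ell)$ along $\Gamma$. In particular
\begin{equation}\label{diffe}
\|\delta_he\|_Z\lesssim\eps_1|h|^\sigma.
\end{equation}

\subsection{The Linearised Equation}
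Let $v$ be a tangent field and $\psi=e\cdot v$. From \eqref{frameid} and \eqref{de},
$$
\dd_te\cdot v=-iA^0_t\psi,\qquad e\cdot(v\x\La\phi)=-i(\phi\cdot\La\phi)\psi,\qquad e\cdot(\phi\x\La v)=i\,e\cdot\La v.
$$
Commuting $e$ with $\La$, we arrive at
\begin{equation}\label{psieq}
(\dd_t-i\La)\psi=-i(A^0_t+\phi\cdot\La\phi)\psi+i\pv\int K(h)\,\delta_he(x)\cdot v(x+h)\,dh+e\cdot\Lc v.
\end{equation}
We pair the right-hand side with $w$, where $\|w\|_{V^2}\leq1$. We claim that all terms but the last contribute $O(\eps_1^2\|\psi\|_{V^2})$. Given this, \eqref{linear} follows from \eqref{emb} and \eqref{duality} once $\eps_1$ is small.

We use \eqref{B} throughout, with $(Z,\sigma)=(B,\frac12)$. By \eqref{A}, the contribution of $A^0_t\psi$ is at most $\|\psi\|_{V^2}$ times a multiple of
$$
\int_0^\infty\|\dd_\rho\nu^\rho\|_B\|\dd_t\nu^\rho\|_B\,d\rho\lesssim\int_0^\infty\beta(\rho)^2\,\frac{d\rho}\rho\lesssim\eps_1^2.
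$$
Since $|\phi|=1$, we have $\phi\cdot\La\phi=\frac12\int K(h)|\delta_h\phi|^2dh$. So the next term is controlled by
\begin{equation}\label{Kbeta}
\int K(h)|h|\beta(|h|)^2\,dh\lesssim\eps_1^2.
\end{equation}

For the singular integral, write $\delta_he=\int_\Gamma de^r$ and insert \eqref{de}. Along $\Gamma$ we have
$$
e^r\cdot v(x+h)=\psi(x+h)+O(\ell|\psi(x+h)|),\qquad\nu^r\cdot v(x+h)=O(\ell|\psi(x+h)|),
$$
the latter because $v$ is tangent. Also $\int_\Gamma A=\int_0^1h\cdot A_x^{|h|}(x+\theta h)\,d\theta$. Hence
\begin{equation}\label{expansion}
\delta_he(x)\cdot v(x+h)=-i\,h\cdot A^{|h|}_x(x)\,\psi(x+h)+O\big((\ell^2+\ell')|\psi(x+h)|\big),
\end{equation}
where
$$
\ell'(x,h)=|h|^2\int_0^1\int_{|h|}^\infty|\na\Omega^\rho_x(x+\theta h)|\,d\rho\,d\theta.
$$
The term $\ell^2$ is handled by \eqref{ell} and \eqref{Kbeta}, since translation preserves $V^2$. Next, $|\na\Omega_x|$ is bounded by a sum of terms $|\na\dd\nu||\dd\nu|$, because the triple product of three tangent vectors vanishes. So $\ell'$ is controlled by
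$$
\int K(h)|h|^2\int_{|h|}^\infty\rho^{-2}\beta(\rho)^2\,d\rho\,dh\lesssim\int_0^\infty\beta(\rho)^2\,\frac{d\rho}\rho\lesssim\eps_1^2.
$$
For the main term of \eqref{expansion} we use the cancellation of the kernel. By \eqref{A}, for $\rho_0>0$,
$$
\int_{|h|>\rho_0}K(h)\,h\cdot A_x^{|h|}(x)\,\psi(x+h)\,dh=\int_{\rho_0}^\infty\Omega^\rho_x(x)\cdot R^{\rho_0,\rho}\psi(x)\,d\rho,
$$
where $R^{\rho_0,\rho}\psi=\int_{\rho_0<|h|<\rho}K(h)h\,\psi(\cdot+h)\,dh$ is a truncated Riesz transform. Its symbol is bounded uniformly in $\rho_0$ and $\rho$, so $\|R^{\rho_0,\rho}\psi\|_{V^2}\lesssim\|\psi\|_{V^2}$. This term is thus controlled by $\int\|\dd_\rho\nu^\rho\|_B\|\na\nu^\rho\|_B\,d\rho\lesssim\eps_1^2$. These bounds hold for the integral of the absolute value and are uniform in $\rho_0$. By Fatou's lemma they survive the limit $\rho_0\to0$. This proves the claim, and with it part (1) of Proposition \ref{mainprop}.

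\section{The frequency localisation errors are negligible}\label{errors}
We shall apply \eqref{linear} to $v=\phi\x\phi_k$. By scaling it suffices to consider $k=0$. Write
$$
\phi=p+\plo+\phh,\qquad\plo=\sum_{j\leq-10}\phi_j,\qquad\hh=\sum_{j>-10}2^{(1-\frac1n)j}\|\phi_j\|_{S_j}.
$$
From the definitions,
\begin{equation}\label{lohi}
\sum_{j>-10}\|\phi_j\|_{E^\theta}\lesssim\hh\quad\Big(0\leq\theta\leq\frac1n\Big),\qquad\|\na\plo\|_X\lesssim\eps_1,\qquad\|\phi_j\|_X\lesssim\eps_12^{-\gamma j}.
\end{equation}
As in \cite{KS,Ma}, the constraint $|\phi|=1$ makes normal components quadratically small.

\begin{lemma}\label{normal}
We have
\begin{equation}\label{normal1}
\|\phi\cdot\na\plo\|_{X\cdot X}\lesssim\eps_1^2,\qquad\|\phi\cdot\phi_j\|_{X\cdot X}\lesssim\eps_1^22^{-2\gamma j}.
\end{equation}
Moreover, for $P\in\{P_0,\tP\}$, $Z\in\{X,L^\infty L^{2n}\}$ and $0\leq\theta\leq1/n$,
\begin{equation}\label{normal2}
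\|\phi\cdot P\phi\|_{Z\cdot E^\theta}\lesssim\eps_1\hh.
\end{equation}
\end{lemma}
\begin{proof}
If $\kappa$ is a Schwartz function of mean zero, then
$$
\phi(x)\cdot\int\kappa(h)\phi(x+h)\,dh=-\frac12\int\kappa(h)|\delta_h\phi(x)|^2\,dh.
$$
With \eqref{diff} this gives \eqref{normal1}. Now let $\kappa$ be the kernel of $P$. For reasons of frequency support,
$$
\int\kappa(h)|\delta_h\plo|^2\,dh=P|\plo|^2-2\plo\cdot P\plo=0.
$$
Hence $\phi\cdot P\phi=-\frac12\int\kappa(h)\,\delta_h(\phi+\plo)\cdot\delta_h\phh\,dh$, and \eqref{normal2} follows from \eqref{diff} and \eqref{lohi}.
\end{proof}

\begin{proposition}\label{errorprop}
We have $\|\Lc(\phi\x\phi_0)\|_{L^1L^2}\lesssim\eps_1^2\hh$.
\end{proposition}
\begin{proof}
By \eqref{jacobi}, $\Lc(\phi\x\phi_0)=\phi\x G$ with
$$
G=P_0(\phi\x\La\phi)-\La(\phi\x\phi_0)+\La\phi\x\phi_0.
$$
This is unchanged if $\phi$ is replaced by $\phi-p$. For a symbol $m$, let $\Tc_m(g_1,g_2)$ be the bilinear operator which multiplies $\hat g_1(\xi)\x\hat g_2(\eta)$ by $m(\xi,\eta)$. Antisymmetrising the symbol of $G$, we find $G=\frac12\Tc_m(\phi-p,\phi-p)$ with
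\begin{equation}\label{symbol}
m=\chi_0(\xi+\eta)(|\eta|-|\xi|)-(|\xi+\eta|-|\xi|)\chi_0(\eta)+(|\xi+\eta|-|\eta|)\chi_0(\xi).
\end{equation}
This $\Tc_m$ is symmetric, and $\Tc_m(\plo,\plo)=0$. Therefore
$$
G=\Tc_m(\plo,\phh)+\frac12\sum_{j,l>-10}\Tc_m(\phi_j,\phi_l).
$$

Let $\Mc$ be the algebra of symbols $\int e^{i(y\cdot\xi+z\cdot\eta)}d\mu(y,z)$ with $\int(1+|y|+|z|)^\gamma d|\mu|<\infty$. It contains $C_c^\infty$. It also contains $|\xi|\chi(c\xi)$ and $|\xi+\eta|\chi(c(\xi+\eta))$ for each $c>0$, since the kernel of $|\xi|\chi(c\xi)$ is $O(\langle y\rangle^{-n-1})$ and $\gamma<1$. For a symbol $m'\in\Mc$, the function $\phi\x\Tc_{m'}(g_1,g_2)$ is the $\mu$-integral of
\begin{equation}\label{triple}
g_1(x+y)\,\big[\phi(x)\cdot g_2(x+z)\big]-g_2(x+z)\,\big[\phi(x)\cdot g_1(x+y)\big].
\end{equation}
We estimate the brackets using
\begin{equation}\label{shift}
\phi(x)\cdot g(x+z)=(\phi\cdot g)(x+z)-\delta_z\phi(x)\cdot g(x+z),\qquad\|\delta_z\phi\|_X\lesssim\eps_1|z|^\gamma.
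\end{equation}

\emph{Low-high interactions.} For $|\xi|\leq2^{-7}$ the symbol vanishes unless $\frac14\leq|\eta|\leq4$, and
$$
m=\big[\chi_0(\xi+\eta)|\eta|-\chi_0(\eta)|\xi+\eta|\big]-|\xi|\big[\chi_0(\xi+\eta)-\chi_0(\eta)\big].
$$
Both brackets are smooth there and vanish at $\xi=0$. By Taylor's formula,
$$
\Tc_m(\plo,\phh)=\sum_{i=1}^n\Tc_{m_i}(\dd_i\plo,\tP\phi)\quad\text{with }m_i\in\Mc.
$$
By \eqref{shift}, \eqref{lohi} and Lemma \ref{normal},
$$
\|\phi(x)\cdot\tP\phi(x+z)\|_{X\cdot Y}\lesssim\eps_1\hh\langle z\rangle^\gamma,\qquad\|\phi(x)\cdot\na\plo(x+y)\|_{X\cdot X}\lesssim\eps_1^2\langle y\rangle^\gamma.
$$
In \eqref{triple} we place the remaining factor $\na\plo$ in $X$, and the remaining factor $\tP\phi$ in $Y$. By \eqref{holder} the result is $O(\eps_1^2\hh)$ in $L^1L^2$.

\emph{High-high interactions.} Let $\tilde\chi_j=\chi_{j-1}+\chi_j+\chi_{j+1}$. We claim that $m(\xi,\eta)\tilde\chi_j(\xi)\tilde\chi_l(\eta)$ is bounded in $\Mc$ uniformly in $j,l>-10$.

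After this localisation, the first term of \eqref{symbol} ranges over a bounded subset of $C_c^\infty$ as a function of $(\xi+\eta,2^{-l}\eta)$. The second term vanishes unless $|l|\leq3$. If $j>20$, it ranges over a bounded subset of $C_c^\infty$ as a function of $(2^{-j}\xi,\eta)$. In the finitely many other cases it lies in the algebra generated by $C_c^\infty$ and $|\xi+\eta|\chi(2^{-30}(\xi+\eta))$. The third term is symmetric to the second. The corresponding kernels are thus concentrated at scales $\lesssim1$, and the claim follows.

By \eqref{shift}, \eqref{lohi} and \eqref{normal1},
$$
\|\phi(x)\cdot\phi_l(x+z)\|_{X\cdot X}\lesssim\eps_1^22^{-\gamma l}\langle z\rangle^\gamma\qquad(l>-10).
$$
So \eqref{triple} and \eqref{holder} give
$$
\|\phi\x\Tc_m(\phi_j,\phi_l)\|_{L^1L^2}\lesssim\eps_1^2\big(2^{-\gamma l}\|\phi_j\|_Y+2^{-\gamma j}\|\phi_l\|_Y\big).
$$
The sum over $j,l>-10$ is $O(\eps_1^2\hh)$.
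\end{proof}

\section{Putting it all together}\label{together}
We now prove part (2) of Proposition \ref{mainprop}. Let $\psi=e\cdot\phi_0=-i\,e\cdot(\phi\x\phi_0)$. By \eqref{linear}, Proposition \ref{errorprop} and Lemma \ref{key},
\begin{equation}\label{psibound}
\|\tP\psi\|_{S_0}\lesssim\|\psi\|_{U^2}\lesssim\|P_0f\|_{L^2}+\eps_1^2\hh.
\end{equation}
To return to $\phi_0=\tP\phi_0$, we use \eqref{frameid} to write
$$
\phi_0=\tP\operatorname{Re}(\bar e\,\tP\psi)+\tP R,\qquad R=\operatorname{Re}\big(\bar e\,(\psi-\tP\psi)\big)+(\phi\cdot\phi_0)\phi.
$$
The norm $S_0$ is monotone and translation invariant, so the first term is controlled by \eqref{psibound}. If $\kappa$ is the kernel of $\tP$, then
$$
\psi-\tP\psi=-\int\kappa(h)\,\delta_he(x)\cdot\phi_0(x+h)\,dh.
$$
We apply \eqref{diffe}, \eqref{lohi} and \eqref{normal2}, first in $X\cdot E^{1/2n}$ and then in $L^\infty L^{2n}\cdot E^0$. This gives
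$$
\|R\|_{L^2L^2}+\|R\|_{L^\infty L^{2n/(n+1)}}\lesssim\eps_1\hh.
$$
By Bernstein's inequality, $\tP R$ is $O(\eps_1\hh)$ in $L^\infty L^2$ and in $L^2L^\infty$. It is therefore $O(\eps_1\hh)$ in $X$ and in $B$ as well.

Put $x_k=\|\phi_k\|_{S_k}$. After rescaling, we have shown that for all $k$,
\begin{equation}\label{recursion}
x_k\lesssim\|P_kf\|_{L^2}+\eps_1\sum_{j>k-10}2^{(1-\frac1n)(j-k)}x_j.
\end{equation}
Fix $k_0$, multiply by $\omega(k-k_0)$ and sum over $k$. All the sums are finite by \eqref{crude}. For $k<j+10$ we have $\omega(k-k_0)\lesssim2^{-\gamma(j-k)}\omega(j-k_0)$, and $\gamma>1-\frac1n$. Hence
$$
\sum_k\omega(k-k_0)x_k\lesssim c_{k_0}[f]+\eps_1\sum_j\omega(j-k_0)x_j.
$$
For small $\eps_1$ the last term can be absorbed, and we get $x_{k_0}\lesssim c_{k_0}[f]$. This completes the proof of Proposition \ref{mainprop}, and hence of Theorem \ref{main}.

\section{Norm inflation}\label{inflation}
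Let $n\in\{2,3\}$ and, after a rotation, $p=(0,0,1)$. Write $x=(x_1,x')$. We construct waves of small amplitude $a$ which travel along the $x_1$ axis and have large transverse width $L$. If $L\gg a^{-1}$, the transverse dispersion is negligible on the nonlinear time scale $a^{-2}$.

\begin{proposition}\label{growth}
Let $N\geq1$ and $\sigma>0$. There are $\tau_0,a_0>0$ such that the following holds whenever $0<a<a_0$ and $L\geq a^{-1-\sigma}$. With $T=\tau_0a^{-2}$ and $\mu=aL^{(n-1)/2}$, there is a smooth solution on $[0,T]$ such that
$$
\|\phi(0)-p\|_{H^m}\leq C_m\mu\quad\text{for all }m,\qquad\|\phi(T)\|_{\dot H^1}\geq N\mu.
$$
The constants $C_m$ do not depend on $N$, $\sigma$, $a$ or $L$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{illposed}, assuming Proposition \ref{growth}]
For (2), take $N$ large and $L=N^{-1}a^{-2}$, so that $\mu=N^{-1/2}$.

For (1) we rescale, as in \cite{CCT}. Conservation of mass and interpolation give
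$$
\|\phi(T)\|_{\dot H^s}\geq\|\phi(T)\|_{\dot H^1}^s\|\phi(0)-p\|_{L^2}^{1-s}\gtrsim N\mu.
$$
Let $\lambda=a^{-2-\sigma}$, and define $L$ by $\lambda^{s-n/2}\mu=N^{-1/2}$, that is,
$$
L^{(n-1)/2}=N^{-1/2}a^{-1-(2+\sigma)(n/2-s)}.
$$
The hypothesis $s<\frac{n+3}4$ says that $1+n-2s>\frac{n-1}2$. So $L\geq a^{-1-\sigma}$ if first $\sigma$ and then $a$ is small. The solution $\phi(\lambda t,\lambda x)$ is initially within $O(N^{-1/2})$ of $p$ in $H^s$. At time $\tau_0a^\sigma$ its $\dot H^s$ norm is $\gtrsim N^{1/2}$.
\end{proof}

\subsection{Stereographic Coordinates}
Let $z=(\phi^{(1)}+i\phi^{(2)})/(1+\phi^{(3)})$, where $\phi^{(j)}$ are the components of $\phi$. For the use of these coordinates in related fractional flows, see \cite{DS} and the references there. The vector field $\phi\mapsto b\x\phi$ on the sphere becomes
$$
ib_3z-\tfrac i2(b_1+ib_2)+\tfrac i2(b_1-ib_2)z^2.
$$
When $b\in\Sp^2$ has coordinate $z'$, this equals $i(z-z')+i(z-z')^2\bar z'/(1+|z'|^2)$. Since $\dd_t\phi(x)=\pv\int K(h)\,\phi(x+h)\x\phi(x)\,dh$, equation \eqref{HWM} becomes
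\begin{equation}\label{stereo}
\dd_tz=i\La z+i\,\Nc\Big(z,z,\frac{\bar z}{1+|z|^2}\Big),\qquad\Nc(g_1,g_2,g_3)=\int K(h)\,\delta_hg_1\,\delta_hg_2\,g_3(\cdot+h)\,dh.
\end{equation}
With $\xi_j$ the frequency of $g_j$, the symbol of $\Nc$ is
\begin{equation}\label{Nsymbol}
|\xi_1+\xi_3|+|\xi_2+\xi_3|-|\xi_1+\xi_2+\xi_3|-|\xi_3|.
\end{equation}
Its absolute value is at most $2\min(|\xi_1|,|\xi_2|)$. Hence $\Nc$ is a bounded trilinear map on the Banach algebra $W$ with norm $\|g\|_W=(2\pi)^{-n}\int(1+|\xi|)|\hat g|\,d\xi$. The group $e^{it\La}$ acts isometrically on $W$.

\subsection{An Explicit Solution of the Resonant Equation}
Let $\Nc_1$ be the one-dimensional version of $\Nc$. The formula below is in the spirit of those in \cite{Po,GL1}; we verify it directly.

\begin{lemma}\label{soliton}
For $0<\eta\leq1$ there is a solution $Q(\tau,y)$ of
\begin{equation}\label{resonant}
\dd_\tau Q=i\,\Nc_1(Q,Q,\bar Q)\qquad\text{on }\R\x\R
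\end{equation}
with the following properties.
\begin{enumerate}
\item Its Fourier transform in $y$ is supported in $[0,\infty)$. The transform and its $\tau$ derivatives are bounded and decay exponentially, locally uniformly in $\tau$.
\item $\|Q(0)\|_{H^m}\leq C_m$ uniformly in $\eta$.
\item For all sufficiently large $\tau$ we have $\|\dd_yQ(\tau)\|_{L^2(2\tau-1,2\tau+1)}\gtrsim\eta^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define
$$
\Sigma=\begin{pmatrix}1+\eta&0\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1\\i\eta\end{pmatrix},\qquad M(\tau)=\begin{pmatrix}-\frac i{2(1+\eta)}&1\\1&-\frac{i\eta^2}2\end{pmatrix}+2\tau\Sigma^2,
$$
and put $\rho(y)=(y-M)^{-1}b$ and $Q=b^T\rho$. The matrix $M$ is symmetric, and one checks entry by entry that
\begin{equation}\label{lyapunov}
M\Sigma-\Sigma\bar M=-ib\bar b^T.
\end{equation}
Every eigenvector $u$ of $M$ has nonzero first component, so $\operatorname{Im}(\bar u^TMu)<0$. The spectrum of $M$ therefore lies in the open lower half-plane, and this remains true for $\eta=0$. Now (1) follows from $\hat Q(\xi)=-2\pi i\,1_{\xi>0}\,b^Te^{-i\xi M}b$, and (2) follows by compactness of $[0,1]$.

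As $\tau\to\infty$, the function $Q(\tau,y+2\tau)$ converges to $-\eta^2/(y+i\eta^2/2)$, locally uniformly together with its derivative. The derivative of the limit has size $\sim\eta^{-2}$ for $|y|\leq\eta^2$. This gives (3).

It remains to verify \eqref{resonant}. The resolvent identity gives $Q(x)-Q(y)=(y-x)\rho(x)^T\rho(y)$. Thus
$$
\Nc_1(Q,Q,\bar Q)=\rho^TJ\rho,\qquad J=\frac1\pi\int\rho\,(\bar Q\rho)^T\,dy.
$$
By \eqref{lyapunov},
$$
\rho\bar\rho^T=i\big[(y-M)^{-1}\Sigma-\Sigma(y-\bar M)^{-1}\big].
$$
It follows that $\int\rho\bar\rho^Tdy=2\pi\Sigma$, and that
$$
\bar Q\rho=\rho\bar\rho^T\bar b=i(y-M)^{-1}\Sigma\bar b-i\Sigma\bar\rho.
$$
The first summand contributes nothing to $J$, because the resulting integrand is holomorphic in the upper half-plane and is $O(|y|^{-2})$. So $J=-2i\Sigma^2$. On the other hand $\dd_\tau Q=\rho^T(\dd_\tau M)\rho=2\rho^T\Sigma^2\rho$, as required.
\end{proof}

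\subsection{Proof of Proposition \ref{growth}}
Choose $\eta$ to be a small multiple of $N^{-1}$, and then $\tau_0$ so large that Lemma \ref{soliton}(3) holds at $\tau=\tau_0$. Fix a real $\zeta\in C_c^\infty(\R^{n-1})$ with $0\leq\zeta\leq1$ and $\zeta=1$ on the unit ball. Set
$$
\mathcal Q(\tau,y,y')=\zeta(y')\,Q\big(\zeta(y')^2\tau,y\big),\qquad z_a(t,x)=a\,\mathcal Q(a^2t,x_1+t,x'/L).
$$
For each $y'$, the function $\mathcal Q$ solves \eqref{resonant}. Its Fourier transform in $(y,y')$ is supported where the first frequency is nonnegative. The transform is bounded and rapidly decreasing, uniformly for $0\leq\tau\leq\tau_0$. In the next two paragraphs constants may depend on $\eta$, $\tau_0$ and $\sigma$. For $0\leq t\leq T$ we have $\|z_a\|_W\lesssim a$ and
$$
\dd_tz_a=i|D_{x_1}|z_a+i\,\Nc_1(z_a,z_a,\bar z_a),
$$
where $\Nc_1$ acts in $x_1$.

This differs from \eqref{stereo} in three ways.
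\begin{itemize}
\item For $0<\theta<1$ and $\xi=(\xi^1,\xi')$ we have $|\xi|-|\xi^1|\leq|\xi'|^{2-\theta}|\xi^1|^{\theta-1}$. So $\|(\La-|D_{x_1}|)z_a\|_W\lesssim_\theta aL^{\theta-2}$.
\item By \eqref{Nsymbol}, the symbols of $\Nc$ and $\Nc_1$ differ by $O(|\xi_1'|+|\xi_2'|+|\xi_3'|)$. This gives an error $O(a^3L^{-1})$ in $W$.
\item Replacing $\bar z_a$ by $\bar z_a/(1+|z_a|^2)$ gives an error $O(a^5)$ in $W$.
\end{itemize}
Choose $\theta$ with $(1+\sigma)(2-\theta)>2$. Then $z_a$ solves \eqref{stereo} up to an error which is $o(a^3)$ in $W$ as $a\to0$, uniformly in $t\in[0,T]$ and $L\geq a^{-1-\sigma}$.

Let $\phi$ be the smooth solution with $z(0)=z_a(0)$. As long as $\|z-z_a\|_W\leq a$ and $t\leq T$, Duhamel's formula gives
$$
\|(z-z_a)(t)\|_W\leq Ca^2\int_0^t\|z-z_a\|_W\,ds+o(a).
$$
By Gronwall's inequality, $\|z-z_a\|_W=o(a)$. The $W$ norm of $z$ controls $\|\na\phi\|_{L^\infty}+\|\La\phi\|_{L^\infty}$. So by Theorem \ref{LWP} and a continuity argument, the solution exists and obeys this bound on all of $[0,T]$.

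Initially $z(0)=a\zeta(x'/L)Q(0,x_1)$. Lemma \ref{soliton}(2) and the Moser estimate give $\|\phi(0)-p\|_{H^m}\leq C_m\mu$, with $C_m$ independent of $\eta$. At time $T$, on the set where $|x_1+T-2\tau_0|\leq1$ and $|x'|\leq L$, we have
$$
|\dd_{x_1}\phi|\geq|\dd_{x_1}z|\geq a\,|\dd_yQ(\tau_0,x_1+T)|-o(a).
$$
By Lemma \ref{soliton}(3), $\|\phi(T)\|_{\dot H^1}\geq c\,\eta^{-1}\mu$ for small $a$, with an absolute constant $c>0$. This is at least $N\mu$ by the choice of $\eta$.\qed

\section{Proof of local wellposedness}\label{local}
We recall why Theorem \ref{LWP} holds. Let $u\in p+H^\infty$ be $\R^3$-valued. The operator $v\mapsto u\x v$ is skew-symmetric, so Calder\'on's commutator estimate gives
$$
|\langle u\x\La v,v\rangle|=\tfrac12|\langle u\x\La v-\La(u\x v),v\rangle|\lesssim\|\na u\|_{L^\infty}\|v\|_{L^2}^2.
$$
For $|\alpha|\leq m$ we also have the usual Moser commutator estimate
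$$
\|\dd^\alpha(u\x\La v)-u\x\La\dd^\alpha v\|_{L^2}\lesssim_m\|\na u\|_{L^\infty}\|v\|_{H^m}+\|\na u\|_{H^{m-1}}\|\La v\|_{L^\infty}.
$$
Together these yield
$$
\frac d{dt}\|\phi-p\|_{H^m}\lesssim_m\big(\|\na\phi\|_{L^\infty}+\|\La\phi\|_{L^\infty}\big)\|\phi-p\|_{H^m}.
$$
The same bound holds uniformly for the Friedrichs regularisations of \eqref{HWM}. The difference $v=\phi-\phi'$ of two solutions satisfies $\dd_tv=\phi\x\La v+v\x\La\phi'$, and so obeys linear $H^m$ estimates with no loss of derivatives in $v$.

These are the estimates on which the theory of quasilinear symmetric hyperbolic systems rests \cite[Chapter 16]{Tay}. They give existence, uniqueness and the continuation criterion in the usual way. Applied to difference quotients, they give smooth dependence on parameters. Finally $\dd_t|\phi|^2=0$, and since $\La$ is symmetric,
$$
\frac12\frac d{dt}\|\phi-p\|_{L^2}^2=-p\cdot\int(\phi-p)\x\La(\phi-p)\,dx=0.
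$$

\begin{thebibliography}{99}

\bibitem{BIKT} I. Bejenaru, A. Ionescu, C. Kenig and D. Tataru. Global Schr\"odinger maps in dimensions $d\geq2$: small data in the critical Sobolev spaces. \emph{Ann. of Math.} 173 (2011).

\bibitem{Br} A. Bressan. The unique limit of the Glimm scheme. \emph{Arch. Rational Mech. Anal.} 130 (1995).

\bibitem{BM} H. Brezis and P. Mironescu. Gagliardo-Nirenberg, composition and products in fractional Sobolev spaces. \emph{J. Evol. Equ.} 1 (2001).

\bibitem{Ca} T. Candy. Multi-scale bilinear restriction estimates for general phases. \emph{Math. Ann.} 375 (2019).

\bibitem{CH} T. Candy and S. Herr. On the division problem for the wave maps equation. \emph{Ann. PDE} 4 (2018). arXiv:1807.02066.

\bibitem{CCT} M. Christ, J. Colliander and T. Tao. Ill-posedness for nonlinear Schr\"odinger and wave equations. arXiv:math/0311048.

\bibitem{DS} A. Dughayshim and A. Schikorra. Global existence of the $s$-Schr\"odinger maps in $n\geq5$. arXiv:2610.17668.

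\bibitem{ERS} E. Eyeson, S. Reyes Farina and A. Schikorra. On uniqueness for half-wave maps in dimension $d\geq3$. arXiv:2211.05652.

\bibitem{GG} P. G\'erard and S. Grellier. The cubic Szeg\H{o} equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem{GL1} P. G\'erard and E. Lenzmann. Global well-posedness and soliton resolution for the half-wave maps equation with rational data. arXiv:2412.03351.

\bibitem{GL2} P. G\'erard and E. Lenzmann. The half-wave maps equation on $\mathbb T$: global well-posedness in $H^{1/2}$ and almost periodicity. arXiv:2602.20895.

\bibitem{GLPR} P. G\'erard, E. Lenzmann, O. Pocovnicu and P. Rapha\"el. A two-soliton with transient turbulent regime for the cubic half-wave equation on the real line. \emph{Ann. PDE} 4 (2018). arXiv:1611.08482.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch. Well-posedness and scattering for the KP-II equation in a critical space. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009); erratum, 27 (2010).

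\bibitem{KT} M. Keel and T. Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} 120 (1998).

\bibitem{KK} A. Kiesenhofer and J. Krieger. Small data global regularity for half-wave maps in $n=4$ dimensions. \emph{Comm. Partial Differential Equations} 46 (2021).

\bibitem{KM} S. Klainerman and M. Machedon. Space-time estimates for null forms and the local existence theorem. \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem{KTV} H. Koch, D. Tataru and M. Vi\c{s}an. \emph{Dispersive Equations and Nonlinear Waves}. Oberwolfach Seminars 45, Birkh\"auser, 2014.

\bibitem{KS} J. Krieger and Y. Sire. Small data global regularity for half-wave maps. \emph{Anal. PDE} 11 (2018).

\bibitem{LS} E. Lenzmann and J. Sok. Derivation of the half-wave maps equation from Calogero-Moser spin systems. arXiv:2007.15323.

\bibitem{Liu} Y. Liu. Global well-posedness for half-wave maps with $S^2$ and $\mathbb H^2$ targets for small smooth initial data. arXiv:2109.13657.

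\bibitem{Ma} K. Marsden. Global solutions to the 3D half-wave maps equation with angular regularity. arXiv:2403.14567.

\bibitem{Po} O. Pocovnicu. Explicit formula for the solution of the Szeg\H{o} equation on the real line and applications. \emph{Discrete Contin. Dyn. Syst.} 31 (2011).

\bibitem{RS} S. Reyes Farina and A. Schikorra. On wave systems with antisymmetric potential in dimension $d\geq4$ and well-posedness for (half-)wave maps. arXiv:2404.19421.

\bibitem{TT} F. Tang and S.-F. Tian. Sharp well-posedness and soliton resolution for the half-wave maps equation in $H^{1/2}_\bullet$. arXiv:2610.36676.

\bibitem{Tao1} T. Tao. Global regularity of wave maps, I and II. \emph{Int. Math. Res. Not.} 2001, no. 6, and \emph{Comm. Math. Phys.} 224 (2001).

\bibitem{Tao2} T. Tao. Geometric renormalization of large energy wave maps. \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (2004), Exp. XI.

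\bibitem{Tao3} T. Tao. A counterexample to an endpoint bilinear Strichartz inequality. arXiv:math/0609849.

\bibitem{Tat} D. Tataru. Rough solutions for the wave maps equation. \emph{Amer. J. Math.} 127 (2005).

\bibitem{Tay} M. Taylor. \emph{Partial Differential Equations III: Nonlinear Equations}. 2nd edition, Springer, 2011.

\bibitem{ZS} T. Zhou and M. Stone. Solitons in a continuous classical Haldane-Shastry spin chain. \emph{Phys. Lett. A} 379 (2015).

\end{thebibliography}

\end{document}
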